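\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bO}{\partial\Omega}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Plurisubharmonic defining functions and finite type]
{Plurisubharmonic defining functions for pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 32T25. Secondary: 32T35, 32U05, 32U35}

\keywords{Plurisubharmonic defining function, finite type,
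Diederich--Forn{\ae}ss exponent, worm domain, pluricomplex Green function}


\begin{document}

\begin{abstract}
A pseudoconvex domain of finite type need not have a plurisubharmonic
defining function of class $C^2$, even locally. We prove that every smoothly
bounded pseudoconvex domain of finite type in $\C^n$ has one of class
$C^{1,\alpha}$ for some $\alpha>0$. For domains of type $m\ge4$ in $\C^2$ one
can take $\alpha=1/(m-1)$, and this exponent is optimal. It follows that the
pluricomplex Green function of a domain of finite type is Lipschitz up to the
boundary.

We also show that near a point of type $4$ in $\C^2$ there is always a
$C^\infty$ plurisubharmonic local defining function. This settles the case
left open by the work of Behrens and of Gallagher and Harz.
\end{abstract}

\maketitle

\vspace{1cm}

Let $\Omega\subset\C^n$, $n\ge2$, be a bounded domain with smooth, that is
$C^\infty$, boundary. A \emph{defining function} of $\Omega$ is a real
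function $\rho$, of class at least $C^1$ on a neighbourhood of
$\overline\Omega$, such that $\Omega=\{\rho<0\}$ and $d\rho\ne0$ on $\bO$.
Convex domains have convex defining functions, and it is a classical problem
to decide how much of this remains true for pseudoconvex domains. We say that
$\Omega$ has property $(D^k)$, resp. $(D^{1,\alpha})$, if it has a
plurisubharmonic defining function of class $C^k$, resp. $C^{1,\alpha}$. We
say that it has property $(L)$ if it carries a negative plurisubharmonic
function $u$ with $u\ge-C\dist(\cdot,\bO)$. Then
\begin{equation}\label{chain}
(D^\infty)\Rightarrow(D^2)\Rightarrow(D^{1,\alpha})\Rightarrow(D^1)
\Rightarrow(L)\Rightarrow\text{pseudoconvex}.
\end{equation}

Strictly pseudoconvex domains have property $(D^\infty)$. For an arbitrary
pseudoconvex $\Omega$, K.~Diederich and J.~E.~Forn{\ae}ss \cite{DF1} found a
substitute: there are a smooth defining function $\rho$ and an exponent
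$\gamma\in(0,1)$ such that $-(-\rho)^\gamma$ is plurisubharmonic in $\Omega$.
Their worm domains \cite{DF2} show that $\gamma$ may have to be arbitrarily
small. Property $(L)$ is the weakest form of the limiting case $\gamma=1$.

\subsection{Domains of finite type}
Suppose that $\Omega$ is pseudoconvex and of finite type in the sense of
D'Angelo. This includes all bounded pseudoconvex domains with real analytic
boundary. Then $\bO$ is $B$-regular by a theorem of Catlin \cite{Ca84}, and
hence every exponent $\gamma<1$ is admissible by a theorem of Sibony
\cite{Si}. Forn{\ae}ss and Herbig \cite{FH} obtained the same range of
exponents for domains with a smooth defining function whose complex Hessian
is non-negative at the boundary points.

At $\gamma=1$ there are obstructions. Forn{\ae}ss \cite{Fo} showed that
$(D^\infty)$ fails for a real analytic version of the worm, and he gave a
smooth domain for which it fails locally. Behrens \cite{Be} found a real
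analytic pseudoconvex hypersurface in $\C^2$ without a smooth
plurisubharmonic local defining function at a point of type $6$. Gallagher
and Harz \cite{GH} gave examples of every even type $m\ge6$ for which even
class $C^2$ is impossible. The positive results require additional geometric
hypotheses, cf. \cite{No,GH}. Two questions remain.

The first is whether finite type implies any of the properties
$(D^{1,\alpha})$, $(D^1)$, $(L)$. As far as we know, even $(L)$ has not been
established, already for real analytic domains in $\C^2$.

The second is whether a local obstruction in the smooth category can occur
at a point of type $4$ in $\C^2$. Gallagher and Harz note that no such
example is known. They divide the points of type $4$ into those of
\emph{strict} and of \emph{weak} type $4$, and they construct a smooth
plurisubharmonic local defining function in the strict case. In the weak case
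they obtain one under the assumption that some smooth defining function is
already plurisubharmonic on the boundary.

\subsection{Main results}
We answer both questions.

\begin{thm}\label{main}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite
type. Then, for some $\alpha>0$, $\Omega$ has a plurisubharmonic defining
function of class $C^{1,\alpha}$, which is smooth and strictly
plurisubharmonic off $\bO$.

If $n=2$ and all boundary points have type at most $m$, where $m\ge4$, then
one can take $\alpha=1/(m-1)$.
\end{thm}

The exponent $1/(m-1)$ is larger than the exponent $1/m$ of the subelliptic
estimate. It cannot be improved.

\begin{thm}\label{sharp}
Let $m\ge4$ be even. Then
$$
\Omega_m=\bigl\{(z,w)\in\C^2;\ z\ne0,\
|w-e^{i\log|z|^2}|^2+(\log|z|^2)^m<1\bigr\}
$$
is a bounded pseudoconvex domain with real analytic boundary and maximal type
$m$. Suppose that $u\in C^{1,\beta}(\overline\Omega_m)$, $0<\beta\le1$, is
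negative and plurisubharmonic in $\Omega_m$ and vanishes on the boundary.
Then $\beta\le1/(m-1)$.
\end{thm}

Thus for type $4$ the best global regularity is $C^{1,1/3}$. Locally there is
no loss at all.

\begin{thm}\label{typefour}
Let $\Omega\subset\C^2$ be a smoothly bounded pseudoconvex domain and let
$p\in\bO$ be a point of type $4$. Then $\Omega$ has a local defining function
that is smooth and plurisubharmonic in a neighbourhood of $p$.
\end{thm}

Together with the examples of \cite{Be,GH}, this shows that in $\C^2$ the
type $m$ of a point guarantees a smooth plurisubharmonic local defining
function if and only if $m\le4$.

By a theorem of B{\l}ocki \cite{Bl}, see also \cite{NPT}, property $(L)$
governs the Lipschitz regularity of the pluricomplex Green function. So
theorem \ref{main} has the following consequence.

\begin{cor}\label{green}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite
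type, and let $g$ be its pluricomplex Green function with pole at a given
point. Then, outside any neighbourhood of the pole, $g$ is Lipschitz up to
the boundary and $-g$ is comparable to $\dist(\cdot,\bO)$.
\end{cor}

\subsection{Organisation of the paper}
Finite type enters the proof of theorem \ref{main} only through Catlin's
bounded weights with large complex Hessian on boundary strips. Summing such
weights over dyadic scales is a familiar device, cf. \cite{Ca89,Cho,St}. We
use it differently in two respects. The weights are added to the signed
distance as a perturbation whose gradient vanishes on the boundary. Moreover,
to correct the Hessian at distance $\delta$ from the boundary we take the
weight of a much thinner strip, of width about $\delta^{1+\alpha}$, and
average it over balls of radius about $\delta$. This second step produces the
optimal exponent, and it is carried out in section \ref{weights}.

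In section \ref{existence} we sum the corrections and prove theorem
\ref{main} and corollary \ref{green}. The construction works under a Dini
condition that is weaker than finite type, see theorem \ref{general}.

Section \ref{four} contains the proof of theorem \ref{typefour}. It is
independent of the other sections.

In section \ref{examples} we study worm domains whose weakly pseudoconvex
points form a circle. Kiselman's minimum principle reduces the problem to one
complex variable. We obtain theorem \ref{sharp}, and examples of infinite
type showing that the Dini condition cannot be dropped.

\subsection{Observations}
For a real $C^2$ function $f$ and $v,v'\in\C^n$ we write
$$
\partial f(v)=\sum_j\frac{\partial f}{\partial z_j}v_j,\qquad
H_f(v,v')=\sum_{j,k}\frac{\partial^2f}{\partial z_j\partial\bar z_k}
v_j\overline{v'_k},\qquad H_f(v)=H_f(v,v).
$$
When the base point matters we write $\partial f(p;v)$ and $H_f(p;v)$. The
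letters $c$, $C$ denote positive constants that may change from line to line.

Let $\Omega$ be smoothly bounded and pseudoconvex. We denote by $r$ the
signed distance to $\bO$, negative in $\Omega$, and we put
$$
S(s)=\{-s<r<0\}.
$$
For $p$ near $\bO$ let $T_p=\{\xi;\ \partial r(p;\xi)=0\}$, and let
$\nu=\nu_p$ be the vector orthogonal to $T_p$ with $\partial r(p;\nu)=1$. It
has length $2$. Every $v\in\C^n$ decomposes as $v=\xi+a\nu$ with $\xi\in T_p$
and $a=\partial r(p;v)$.

The least eigenvalue of $H_r$ on $T_p$ is a Lipschitz function of $p$, and it
is non-negative on $\bO$. Hence $H_r(\xi)\ge-C|r||\xi|^2$, and consequently
\begin{equation}\label{levi}
H_r(\xi+a\nu)\ge|H_r(\xi)|-C\bigl(|r||\xi|^2+|\xi||a|+|a|^2\bigr).
\end{equation}

For real functions $f$, $h$ we have
\begin{equation}\label{product}
\begin{split}
e^{-h}H_{fe^h}(v,v')={}&H_f(v,v')+\partial f(v)\overline{\partial h(v')}
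+\partial h(v)\overline{\partial f(v')}\\
&+f\bigl(H_h(v,v')+\partial h(v)\overline{\partial h(v')}\bigr).
\end{split}
\end{equation}
Taking $f=\chi^2$, $h=\lambda$ and using $4xy\le\frac12x^2+8y^2$, we get
\begin{equation}\label{cutoff}
e^{-\lambda}H_{\chi^2e^\lambda}(v)\ge\chi^2H_\lambda(v)
+\tfrac12\chi^2|\partial\lambda(v)|^2-8|\partial\chi(v)|^2-|H_{\chi^2}(v)|.
\end{equation}

\bigskip
\section{Construction of averaged weights}\label{weights}
\medskip

In this section and the next, $\Omega\subset\C^n$ is a smoothly bounded
pseudoconvex domain.

We call a smooth positive function $\omega(\delta)$, defined for small
$\delta>0$, a \emph{gauge} if $\omega$ is non-decreasing,
$\omega(\delta)/\delta$ is non-increasing and tends to $\infty$ as
$\delta\to0$, and the Dini condition holds:
$$
\omega_1(\delta):=\int_0^\delta\omega(x)\,\frac{dx}x<\infty .
$$
Then $\omega(\delta)\le\omega_1(\delta)\to0$ as $\delta\to0$, and
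\begin{equation}\label{doubling}
\omega(\delta)\le\omega(M\delta)\le M\omega(\delta)\qquad\text{for }M\ge1 .
\end{equation}
The main example is $\omega(\delta)=\delta^\alpha$ with $0<\alpha<1$.

\begin{defn}
We say that $\Omega$ \emph{satisfies} $(P_\omega)$ if there is $c_0>0$ with
the following property. For every small $\delta>0$ there is a $C^2$ function
$\lambda$ on $S(\delta\omega(\delta))$ such that
$$
0\le\lambda\le1,\qquad H_\lambda(v)\ge c_0\,\omega(\delta)^{-2}|v|^2
\quad\text{for all }v\in\C^n .
$$
\end{defn}

We use the following result, see \cite[Theorem 9.2]{Ca87} for the first
statement and \cite[Section 3]{Ca89} for the second.

\begin{thm}\label{catlin}{\rm (Catlin)}
Let $p\in\bO$ be a point of finite type. There are a neighbourhood $U$ of $p$
and $\varepsilon,c>0$ such that for every small $s>0$ there is a smooth
function $\lambda$ on $U\cap S(s)$ with $0\le\lambda\le1$ and
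$H_\lambda(v)\ge cs^{-2\varepsilon}|v|^2$. If $n=2$ and $p$ has type $m$,
then one can take $\varepsilon=1/m$.
\end{thm}

\begin{cor}\label{finitetype}
If $\Omega$ is of finite type, then it satisfies $(P_\omega)$ with
$\omega(\delta)=\delta^\alpha$ for some $\alpha\in(0,1)$. If $n=2$ and the
type is at most $m$, $m\ge4$, then this holds with $\alpha=1/(m-1)$.
\end{cor}

\begin{proof}
Cover $\bO$ by finitely many sets $U_i$ as in theorem \ref{catlin}, with a
common exponent $\varepsilon\le1/4$. In the second case take
$\varepsilon=1/m$. Choose $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$
near $\bO$. If $\lambda_i$ is the weight on $U_i\cap S(s)$, put
$\lambda=\sum\chi_i^2e^{\lambda_i-1}$. Then $0\le\lambda\le1$, and by
\eqref{cutoff} we have $H_\lambda(v)\ge(cs^{-2\varepsilon}-C)|v|^2$ on
$S(s)$. Let $\alpha=\varepsilon/(1-\varepsilon)$ and $s=\delta^{1+\alpha}$.
Then $s^{-2\varepsilon}=\delta^{-2\alpha}$, which gives $(P_\omega)$.
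\end{proof}

The weight of $(P_\omega)$ lives on a one-sided strip of width
$\delta\omega(\delta)$, and nothing is assumed about the size of its
derivatives. We replace it by a function that is smooth at the scale $\delta$
and is useful on the whole strip $|r|\le4\delta$. The price is a negative
multiple of the Levi form, which will later be absorbed by the first term of
\eqref{levi}.

\begin{prop}\label{average}
Suppose that $\Omega$ satisfies $(P_\omega)$ for a gauge $\omega$. There are
$c,C>0$ such that for every small $\delta>0$ there is a real function
$b\in C^\infty(\C^n)$ with the following properties, where
$\omega=\omega(\delta)$. Firstly,
\begin{equation}\label{size}
|\nabla^kb|\le C\delta^{1-k}\omega,\qquad k=0,1,2 .
\end{equation}
Secondly, if $|r(p)|\le4\delta$ and $\xi\in T_p$, then there is a number
$E=E(p,\xi)\ge0$ such that, at $p$,
\begin{gather}
H_b(\xi)\ge c\,\frac\delta\omega\,|\xi|^2+cE-C|H_r(\xi)|,\label{tangential}\\
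|\partial b(\xi)|+\delta\,|H_b(\xi,\nu)|\le C(\delta\omega E)^{1/2}.
\label{mixed}
\end{gather}
\end{prop}

\begin{proof}
Let $M\ge1$ be a constant to be fixed below. Until then $c$ and $C$ do not
depend on $M$. Put
$$
s=M\delta\,\omega(M\delta),\qquad S=S(s).
$$
If $\delta$ is small, depending on $M$, then $s\le\delta$. Condition
$(P_\omega)$, applied with $M\delta$ in place of $\delta$, gives $\lambda$ on
$S$ with $0\le\lambda\le1$ and
\begin{equation}\label{large}
H_\lambda(v)\ge c_0M^2\,\frac{\delta^2}{s^2}\,|v|^2 .
\end{equation}

Fix $\chi_0\in C_c^\infty((-1,0))$ with $0\le\chi_0\le1$ and $\chi_0=1$ on
$[-\frac23,-\frac13]$. Let $\chi=\chi_0(r/s)$ and
$$
\psi=\chi^2e^\lambda ,
$$
extended by zero. This is a $C^2$ function with compact support in $S$. Fix
also a real function $\theta\in C_c^\infty(B(0,8))$ with $\theta=1$ on
$B(0,7)$. We define
$$
k(x)=\delta^{1-2n}\theta(x/\delta)^2,\qquad
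b(p)=\int k(p-q)\psi(q)\,dq .
$$
Since $\bO$ is smooth and $s\le\delta$, for every $p$ we have
\begin{equation}\label{volupper}
\vol\bigl(S\cap B(p,8\delta)\bigr)\le Cs\delta^{2n-1}.
\end{equation}
If $|r(p)|\le4\delta$, then $B(p,7\delta)$ contains a ball of radius
$3\delta$ centred on $\bO$, so
\begin{equation}\label{vollower}
\vol\bigl(\{\chi=1\}\cap B(p,7\delta)\bigr)\ge cs\delta^{2n-1}.
\end{equation}
Differentiating the kernel and using \eqref{volupper}, we get
$|\nabla^jb|\le Cs\delta^{-j}$ for $j=0,1,2$.

Now fix $p$ with $|r(p)|\le4\delta$ and $\xi\in T_p$. We regard $\xi$ as a
constant vector. For $q\in B(p,8\delta)$,
$$
|\partial r(q;\xi)|\le C\delta|\xi|,\qquad
|H_r(q;\xi)|\le|H_r(p;\xi)|+C\delta|\xi|^2 .
$$
As $\delta/s\le\delta^2/s^2$, it follows that
$$
|\partial\chi(q;\xi)|^2+|H_{\chi^2}(q;\xi)|\le CA,\qquad
A:=\frac{\delta^2}{s^2}|\xi|^2+\frac1s|H_r(p;\xi)| .
$$
We also have
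$|\partial\psi(\xi)|^2\le C\chi^2|\partial\lambda(\xi)|^2
+C|\partial\chi(\xi)|^2$. Therefore \eqref{cutoff} and \eqref{large} give,
for $q\in S\cap B(p,8\delta)$,
\begin{equation}\label{pointwise}
H_\psi(q;\xi)\ge c_0M^2\,\frac{\delta^2}{s^2}\,\chi(q)^2|\xi|^2
+c|\partial\psi(q;\xi)|^2-CA .
\end{equation}
Define
$$
E=\int k(p-q)|\partial\psi(q;\xi)|^2\,dq .
$$
We multiply \eqref{pointwise} by $k(p-q)$ and integrate over $S$. By
\eqref{volupper} and \eqref{vollower},
$$
H_b(p;\xi)\ge(cM^2-C)\,\frac{\delta^2}s\,|\xi|^2+cE-C|H_r(p;\xi)| .
$$
Fix $M$ so that $cM^2-C\ge1$. By \eqref{doubling},
$\delta\omega\le s\le M^2\delta\omega$. This proves \eqref{size} and
\eqref{tangential}.

To prove \eqref{mixed} we put one derivative on $\psi$ and the other one on
the kernel:
$$
|\partial b(p;\xi)|+\delta|H_b(p;\xi,\nu)|\le
C\int_S\bigl(k+\delta|\nabla k|\bigr)(p-q)\,|\partial\psi(q;\xi)|\,dq .
$$
Since $k$ is a square, $k+\delta|\nabla k|\le C(\delta^{1-2n}k)^{1/2}$. By
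the Cauchy--Schwarz inequality and \eqref{volupper}, the integral is at most
$C(sE)^{1/2}$.
\end{proof}

Next we localise $b$ to the set where $|r|$ is comparable to $\delta$. Fix a
smooth function $\varphi$ on $\R$ with compact support in
$\{\frac12<|x|<4\}$, such that $0\le\varphi\le1$ and $\varphi(x)=1$ for
$1\le|x|\le2$.

\begin{cor}\label{block}
In the situation of proposition \ref{average} let
$B_\delta=\varphi(r/\delta)^2\,b$. Then
$|\nabla^kB_\delta|\le C\delta^{1-k}\omega$ for $k=0,1,2$. If
$|r(p)|\le4\delta$, $\xi\in T_p$ and $a\in\C$, then at $p$
$$
H_{B_\delta}(\xi+a\nu)\ge c\,\varphi(r/\delta)^2\,\frac\delta\omega\,|\xi|^2
-C\Bigl(|H_r(\xi)|+|\xi||a|+\frac\omega\delta|a|^2\Bigr).
$$
\end{cor}

\begin{proof}
The first claim follows from \eqref{size}. In particular
$|H_{B_\delta}(\nu)|\le C\omega/\delta$. Since $\partial r(\xi)=0$ and
$\partial r(\nu)=1$, we have, with $\varphi$ and $\varphi'$ evaluated at
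$r/\delta$,
\begin{align*}
H_{B_\delta}(\xi)&=\varphi^2H_b(\xi)
+2\varphi\varphi'\delta^{-1}b\,H_r(\xi),\\
H_{B_\delta}(\xi,\nu)&=\varphi^2H_b(\xi,\nu)
+2\varphi\varphi'\delta^{-1}\bigl(\partial b(\xi)+b\,H_r(\xi,\nu)\bigr).
\end{align*}
Here $|b|/\delta\le C$. So \eqref{tangential} and \eqref{mixed} give
\begin{align*}
H_{B_\delta}(\xi)&\ge c\varphi^2\,\frac\delta\omega\,|\xi|^2+c\varphi^2E
-C|H_r(\xi)|,\\
2|a||H_{B_\delta}(\xi,\nu)|&\le
C\varphi E^{1/2}\Bigl(\frac\omega\delta\Bigr)^{1/2}|a|+C|\xi||a|
\le c\varphi^2E+C\frac\omega\delta|a|^2+C|\xi||a| ,
\end{align*}
where we may take the same $c$ in both lines. The terms containing $E$
cancel.
\end{proof}

\bigskip
\section{Domains of finite type have $C^{1,\alpha}$ plurisubharmonic
defining functions}\label{existence}
\medskip

We deduce theorem \ref{main} from the following statement.

\begin{thm}\label{general}
Suppose that $\Omega$ satisfies $(P_\omega)$ for a gauge $\omega$. Then
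$\Omega$ has a plurisubharmonic defining function $\rho$ of class $C^1$,
which is smooth and strictly plurisubharmonic off $\bO$. For small $d=|r|>0$
it satisfies
\begin{equation}\label{regularity}
|\rho-r|\le Cd\,\omega_1(d),\quad|\nabla(\rho-r)|\le C\omega_1(d),\quad
|\nabla^2(\rho-r)|\le C\,\frac{\omega(d)}d .
\end{equation}
\end{thm}

\begin{proof}
We first construct $\rho$ near the boundary. Let $j_0$ be large and let
$$
B=\sum_{j\ge j_0}B_{2^{-j}} ,
$$
with $B_\delta$ as in corollary \ref{block}. The sum is locally finite off
$\bO$ and vanishes on $\bO$. Consider a point $p$ with $d=|r(p)|>0$ small,
and write $\omega=\omega(d)$. Only the terms with $d/4<2^{-j}<2d$ contribute
at $p$. There are at most three of them, and for each of them
$\omega(2^{-j})$ is comparable to $\omega$ by \eqref{doubling}. For at least
one of them $\varphi(2^jr(p))=1$. Hence there are $c_1,C_1>0$ such that, for
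$v=\xi+a\nu$,
\begin{equation}\label{sum}
H_B(v)\ge c_1\frac d\omega|\xi|^2
-C_1\Bigl(|H_r(\xi)|+|\xi||a|+\frac\omega d|a|^2\Bigr).
\end{equation}
Moreover $|\nabla^kB|\le Cd^{1-k}\omega$ for $k=0,1,2$.

Let $\Psi(x)=\int_0^{|x|}\omega_1(y)\,dy$. Then $|\Psi'(x)|=\omega_1(|x|)$
and $\Psi''(x)=\omega(|x|)/|x|$ for $x\ne0$. We set
$$
\rho=r+\kappa B+K\Psi(r),\qquad\kappa=\frac1{2C_1},
$$
where $K$ is a large constant. This function satisfies \eqref{regularity}.
In particular it is $C^1$, and $d\rho=dr$ on $\bO$. Off $\bO$ it is smooth
and
$$
H_\rho(v)=\bigl(1+K\Psi'(r)\bigr)H_r(v)+\kappa H_B(v)
+K\frac\omega d|a|^2 .
$$
Suppose that $d$ is so small that $K\omega_1(d)\le\frac12$ and $d\le\omega$.
We apply \eqref{levi} and \eqref{sum}. By the choice of $\kappa$ the total
coefficient of $|H_r(\xi)|$ is non-negative. Thus
$$
H_\rho(v)\ge(\kappa c_1-C_2\omega)\frac d\omega|\xi|^2-C_2|\xi||a|
+(K-C_2)\frac\omega d|a|^2 ,
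$$
where $C_2$ does not depend on $K$. Now
$$
C_2|\xi||a|\le\frac{\kappa c_1}2\,\frac d\omega|\xi|^2
+\frac{C_2^2}{2\kappa c_1}\,\frac\omega d|a|^2 .
$$
Take $K=1+C_2+C_2^2/(2\kappa c_1)$. Since $\omega(d)\to0$, there is $d_0>0$
such that, for $0<|r|<2d_0$, the form $H_\rho$ is positive definite and
$|\rho-r|\le|r|/2$.

By \eqref{regularity} and the Dini condition, the second derivatives of
$\rho$ are locally integrable. As $\nabla\rho$ is continuous across $\bO$,
they are also its second derivatives in the sense of distributions. So $\rho$
is plurisubharmonic on $\{|r|<2d_0\}$.

It remains to extend $\rho$ to the rest of $\Omega$. Choose $R$ large and
then $\varepsilon>0$ small, so that $\rho'=\varepsilon(|z|^2-R^2)$ satisfies
$-d_0/4<\rho'<0$ on $\{r\le2d_0\}$. Then $\rho>\rho'$ on
$\{0\le r<2d_0\}$, and $\rho<\rho'-d_0/4$ on $\{-2d_0<r<-d_0\}$. Consider a
regularised maximum of $\rho$ and $\rho'$ with a sufficiently small
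regularisation parameter. It equals $\rho$ near the first set and $\rho'$ on
the second one. It is negative in $\Omega$, and smooth and strictly
plurisubharmonic off $\bO$. Extended by $\rho'$ to $\{r\le-2d_0\}$, it is the
required function.
\end{proof}

\subsection{End of proof of theorem \ref{main}}
By corollary \ref{finitetype} we may apply theorem \ref{general} with
$\omega(\delta)=\delta^\alpha$. Let $f=\rho-r$. By \eqref{regularity},
$|\nabla f|\le C|r|^\alpha$ and $|\nabla^2f|\le C|r|^{\alpha-1}$. Let $p,q$
be near $\bO$, with $|r(q)|\le|r(p)|$. If $|p-q|\ge|r(p)|/2$, then the first
bound gives $|\nabla f(p)-\nabla f(q)|\le C|p-q|^\alpha$. Otherwise the same
inequality follows from the second bound, applied on the segment $[p,q]$.
Hence $\rho$ is $C^{1,\alpha}$. \qed

\begin{rem}
The value of $B_\delta$ at $p$ depends only on the weight in $B(p,8\delta)$.
So the same proof gives a $C^{1,\alpha}$ plurisubharmonic local defining
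function near any pseudoconvex boundary point of finite type. For instance
Behrens' example has one of class $C^{1,1/5}$.
\end{rem}

\subsection{Proof of corollary \ref{green}}
For completeness we include the argument, cf. \cite{Bl}. Let the pole be $0$.
Recall that $g$ is the largest negative plurisubharmonic function on $\Omega$
with $g\le\log|z|+O(1)$ at $0$. Suppose that
$B(0,2\varepsilon)\subset\Omega\subset B(0,R)$, and let $\rho$ be given by
theorem \ref{main}. Choose $A$ so that $A\rho<\log(\varepsilon/R)$ for
$|z|=\varepsilon$. The function equal to $\log(|z|/R)$ for
$|z|\le\varepsilon$ and to $\max\{\log(|z|/R),A\rho\}$ elsewhere is negative
and plurisubharmonic. Hence $g\ge A\rho\ge-C\dist(\cdot,\bO)$ for
$|z|\ge\varepsilon$. The opposite bound is Hopf's lemma.

Let $T$ be a linear map with $\tau=\|T-I\|>0$ small. If $z\in\Omega$ and
$Tz\in\bO$, then $\dist(z,\bO)\le R\tau$, so $g\ge-C'\tau$ near $z$.
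Therefore the function equal to $\max\{g,\,g\circ T-C'\tau\}$ on
$\Omega\cap T^{-1}\Omega$ and to $g$ on the rest of $\Omega$ is negative and
plurisubharmonic, with a logarithmic pole at $0$. It follows that
$g\circ T\le g+C'\tau$. If $z'$ is close to $z\ne0$, then there is $T$ with
$Tz=z'$ and $\tau=|z-z'|/|z|$. Thus $g(z')-g(z)\le C'|z-z'|/|z|$ whenever
$|z-z'|/|z|$ is smaller than a fixed constant. As $g$ is bounded away from
the pole, this proves the corollary. \qed

\bigskip
\section{Smooth defining functions at points of type $4$}\label{four}
\medskip

In this section we prove theorem \ref{typefour}. All functions are smooth
germs at $p$. Fix vector fields $L$, $N$ of type $(1,0)$ such that $L\ne0$,
$Lr=0$ and $Nr=1$, and put $\Lambda=H_r(L)$. The restriction of $\Lambda$ to
$\bO$ is the Levi form. To say that $p$ has type $4$ means that $\Lambda$,
$L\Lambda$ and $\bar L\Lambda$ vanish at $p$, while some second derivative of
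$\Lambda$ along $L$ and $\bar L$ does not, cf. \cite{Ko,GH}.

As in \cite{GH}, we look for a defining function of the form $re^h$ by
prescribing $Lh$ and $H_h(L)$ up to errors of order $\sqrt\Lambda$. Since $h$
is real, the equation for $Lh$ is overdetermined. The new point is that it is
enough to solve it on a surface, where it reduces to an ordinary differential
equation. This works for strict and weak type $4$ alike.

The function $\Lambda|_{\bO}$ has a minimum at $p$. Its real Hessian at $p$
is therefore a well defined non-negative form, and it is not zero on the
complex tangent line. After multiplying $L$ by a constant of modulus one we
may suppose that
$$
L=X+iY,\qquad X^2\Lambda(p)>0,
$$
with real vector fields $X$, $Y$. Let
$$
\sigma=X\Lambda,\qquad\Sigma=\{r=\sigma=0\}.
$$
As $Xr=0$ and $X\sigma\ne0$, the differentials $dr$ and $d\sigma$ are
independent. So $\Sigma$ is a smooth surface through $p$, and every function
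vanishing on $\Sigma$ is $O(|r|+|\sigma|)$.

A non-negative $C^2$ function $f$ satisfies $|df|^2\le Cf$ locally. Hence
$\sigma^2\le C\Lambda$ on $\bO$. Let $\pi$ be the nearest point projection
onto $\bO$. Since $\sigma-\sigma\circ\pi=O(|r|)$, we can write
\begin{equation}\label{expansion}
\Lambda=\Lambda\circ\pi+r\Lambda_1,\qquad
\Lambda\circ\pi\ge c\sigma^2-Cr^2,
\end{equation}
where $\Lambda_1$ is smooth.

\begin{lem}\label{jet}
There is a real function $h$ such that, on $\Sigma$,
$$
H_r(L,N)+Lh=0,\qquad\Lambda_1+H_h(L)+|Lh|^2=0 .
$$
\end{lem}

\begin{proof}
Let $A=-H_r(L,N)$. The real vector field $V=(X\sigma)Y-(Y\sigma)X$ does not
vanish, and $Vr=V\sigma=0$. So it is tangent to $\Sigma$. The equation $Lh=A$
is equivalent to
$$
Vh=(X\sigma)\im A-(Y\sigma)\re A,\qquad Xh=\re A .
$$
We solve the first of these on $\Sigma$ by integrating along the trajectories
of $V$, and we extend the solution to a real function $h_0$. Then
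$$
h_1=h_0+\sigma\,\frac{\re A-Xh_0}{X\sigma}
$$
satisfies both equations on $\Sigma$.

Let $h=h_1+k\sigma^2$. On $\Sigma$ we have $Lh=Lh_1$ and
$H_h(L)=H_{h_1}(L)+2k|L\sigma|^2$. Since $L\sigma\ne0$, we may take
$k=-\bigl(\Lambda_1+H_{h_1}(L)+|Lh_1|^2\bigr)/(2|L\sigma|^2)$.
\end{proof}

\begin{lem}\label{almost}
The defining function $\rho_0=re^h$ satisfies, for some $C_0>0$ and all
$v\in\C^2$,
$$
H_{\rho_0}(v)\ge-C_0\bigl(\rho_0^2|v|^2+|\partial\rho_0(v)|^2\bigr).
$$
\end{lem}

\begin{proof}
By \eqref{product} and \eqref{expansion},
\begin{align*}
e^{-h}H_{\rho_0}(L)&=\Lambda\circ\pi
+r\bigl(\Lambda_1+H_h(L)+|Lh|^2\bigr),\\
e^{-h}H_{\rho_0}(L,N)&=\bigl(H_r(L,N)+Lh\bigr)+O(|r|).
\end{align*}
Both brackets vanish on $\Sigma$ by lemma \ref{jet}, so they are
$O(|r|+|\sigma|)$. Hence
$$
H_{\rho_0}(L)\ge c\sigma^2-Cr^2,\qquad
|H_{\rho_0}(L,N)|\le C(|r|+|\sigma|).
$$
For $v=xL+yN$ this gives
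$$
H_{\rho_0}(v)\ge(c\sigma^2-Cr^2)|x|^2-C(|r|+|\sigma|)|x||y|-C|y|^2
\ge-C\bigl(r^2|x|^2+|y|^2\bigr).
$$
It remains to note that
$y=\partial r(v)=e^{-h}\partial\rho_0(v)-r\,\partial h(v)$.
\end{proof}

\subsection{End of proof of theorem \ref{typefour}}
Let $G=K+4C_0|z|^2$ and $\rho=\rho_0+G\rho_0^2$, where $K$ is a large
constant. Then $\rho$ is a smooth local defining function and
$$
H_\rho(v)=(1+2G\rho_0)H_{\rho_0}(v)+2G|\partial\rho_0(v)|^2
+4\rho_0\re\bigl(\partial\rho_0(v)\overline{\partial G(v)}\bigr)
+4C_0\rho_0^2|v|^2 .
$$
Near $p$ we have $0\le1+2G\rho_0\le2$. There, by lemma \ref{almost},
$$
H_\rho(v)\ge2C_0\rho_0^2|v|^2-C|\rho_0||v||\partial\rho_0(v)|
+2(K-C_0)|\partial\rho_0(v)|^2 ,
$$
with $C$ independent of $K$. If $K$ is large, then
$H_\rho(v)\ge C_0\rho_0^2|v|^2\ge0$. \qed

\bigskip
\section{The exponent and the Dini condition cannot be improved}
\label{examples}
\medskip

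Our examples are variants of the worm domains of \cite{DF2,Fo}. Let
$\eta:\R\to[0,\infty)$ be a smooth even convex function that vanishes exactly
at $0$ and satisfies $\eta''(0)=0$ and $\eta(1)\ge1$. Put
\begin{gather*}
Q(t,w)=|w-e^{it}|^2-1+\eta(t)=|w|^2-2\re(we^{-it})+\eta(t),\\
W_\eta=\{(z,w)\in\C^2;\ z\ne0,\ Q(\log|z|^2,w)<0\}.
\end{gather*}
We write $t=\log|z|^2$ throughout.

\begin{lem}\label{worm}
$W_\eta$ is a smoothly bounded pseudoconvex domain. It is strictly
pseudoconvex off the circle $\Gamma=\{|z|=1,\ w=0\}$.
\end{lem}

\begin{proof}
$W_\eta$ is a union of discs over an annulus, and $|t|\le1$, $|w|\le2$ on its
closure. If $Q=0$ and $\partial Q/\partial\bar w=w-e^{it}=0$, then
$\eta(t)=1$ and $\partial Q/\partial t=\eta'(t)\ne0$. So $dQ\ne0$ on the
boundary.

Take $\zeta=\log z^2=t+iy$ and $w$ as local coordinates. The local defining
function
\begin{equation}\label{localdef}
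e^yQ=|we^{-i\zeta/2}|^2-2\re(we^{-i\zeta})+e^y\eta(t)
\end{equation}
satisfies, for $v=(v_\zeta,v_w)$,
\begin{equation}\label{wormhessian}
e^{-y}H_{e^yQ}(v)=q(v)+\tfrac14(\eta''+\eta)|v_\zeta|^2,\qquad
q(v):=|v_w-\tfrac i2wv_\zeta|^2 .
\end{equation}
This form is non-negative, and it is positive definite for $t\ne0$. For $t=0$
its kernel is spanned by $v=(1,\frac i2w)$, and
$\partial(e^yQ)(v)=\frac i2we^{-i\zeta}$. So the kernel is not complex
tangent unless $w=0$.
\end{proof}

The function $\eta(t)/t$ is strictly increasing for $t>0$, and it is $o(t)$
as $t\to0$. For small $R>0$ we define $\tau(R)>0$ by
$$
\eta(\tau(R))=R\,\tau(R).
$$
Then $\tau$ is increasing, and $\tau(R)\to0$, $R=o(\tau(R))$ as $R\to0$.

We shall use Kiselman's minimum principle \cite{Ki} in the following form.
Let $D\subset\C^2$ be a pseudoconvex open set, with coordinates $(\zeta,w)$,
which is invariant under imaginary translations of $\zeta$ and has connected
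fibres over the $w$-plane. Let $u$ be a bounded plurisubharmonic function on
$D$ independent of $\im\zeta$. Then $w\mapsto\inf_\zeta u(\zeta,w)$ is
subharmonic on the projection of $D$.

\begin{prop}\label{obstruction}
Let $u$ be a negative plurisubharmonic function on $W_\eta$ such that
$u\ge-C\dist(\cdot,\partial W_\eta)$. Then
\begin{enumerate}
\item
the series $\sum_j\tau(2^{-j})$ converges;
\item
if $u\in C^{1,\beta}(\overline W_\eta)$, $0<\beta\le1$, then
$\tau(R)\le CR^\beta$ for small $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Averaging over the rotations of $z$ preserves all the hypotheses. So we may
suppose that $u=u(t,w)$. By the hypothesis and Hopf's lemma, $u=hQ$ with
$c\le h\le C$.

For fixed $w$ we have $Q_{tt}+Q=|w|^2+\eta''+\eta\ge0$. This says that
$Q/\cos t$ is a convex function of $\tan t$ for $|t|<\pi/2$. Hence
$I_w=\{t;\ Q(t,w)<0\}\subset(-1,1)$ is an interval. By the minimum principle,
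applied to $D=\{Q(\re\zeta,w)<0\}$, the function
$$
F(w)=\sup_{t\in I_w}\bigl(-u(t,w)\bigr)
$$
is superharmonic on the open set $U=\{w;\ I_w\ne\emptyset\}$.

Let $w=Re^{i\phi}$ with $R>0$ small and $|\phi|\le\pi/2$, and write
$\tau=\tau(R)$. Take $t=\tau$ if $\phi\ge0$ and $t=-\tau$ otherwise. Then
$|\phi-t|\le\pi/2-\tau$, so
$$
-Q(t,w)\ge2R\sin\tau-R^2-R\tau\ge\tfrac12R\tau .
$$
On the other hand $-Q\le2|w|$ everywhere. Thus $U$ contains all these points
$w$, including those on the imaginary axis, and
\begin{equation}\label{twosided}
cR\,\tau(R)\le F(Re^{i\phi})\le CR\qquad\text{for }|\phi|\le\pi/2 .
\end{equation}

Consider the Carleman mean
$$
J(R)=\frac1R\int_{-\pi/2}^{\pi/2}F(Re^{i\phi})\cos\phi\,d\phi .
$$
By \eqref{twosided}, $0\le J\le C$. We claim that, for small $R$,
\begin{equation}\label{decrease}
J(R)-J(2R)\ge c\,\tau(R).
\end{equation}
Let $f(x)=e^xJ(e^x)$. If $F$ is smooth, then superharmonicity and two
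integrations by parts in $\phi$ give
$$
f''(x)-f(x)\le-F(ie^x)-F(-ie^x).
$$
In terms of $\Phi(X)=XJ(\sqrt X)=\sqrt X\,f(\frac12\log X)$ this reads
\begin{equation}\label{concave}
\Phi''(X)\le-\tfrac14X^{-3/2}\bigl(F(i\sqrt X)+F(-i\sqrt X)\bigr).
\end{equation}
In general, near any closed half-annulus contained in $U$, $F$ is a bounded
pointwise limit of smooth positive superharmonic functions. So $\Phi$ is
concave on an interval $(0,X_0)$, and \eqref{concave} holds in the sense of
distributions. By \eqref{twosided}, $\Phi''(X)\le-c\,\tau(\sqrt X)/X$.

Let $X=R^2$. As $\Phi$ is concave and non-negative on $(0,X_0)$, its right
derivative at $X$ is at most $\Phi(X)/X=J(R)$. Hence $\Phi'\le J(R)$ on
$(X,2X)$ and $\Phi'\le J(R)-c\,\tau(R)$ on $(2X,4X)$. Integrating, we get
$$
4XJ(2R)=\Phi(4X)\le4XJ(R)-2cX\tau(R).
$$
This proves \eqref{decrease}. Since $J$ is bounded, (1) follows by summation.

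Suppose now that $u$ is $C^{1,\beta}$. It vanishes on the boundary, and
$dQ\ne0$ there, so $h=u/Q$ is H\"older continuous of exponent $\beta$ on
$\overline W_\eta$. We show that, for $\re w\ge0$ and small $R=|w|>0$,
\begin{equation}\label{homogeneous}
F(2w)\ge2F(w)-CR^{1+\beta}.
\end{equation}
Let $t\in I_w$. We have
$$
Q(t,2w)=2Q(t,w)+2R^2-\eta(t)\le2Q(t,w)+2R^2 .
$$
If $Q(t,2w)\ge0$, then $-Q(t,w)\le R^2$, and so
$-2u(t,w)\le CR^2\le F(2w)+CR^2$. If $Q(t,2w)<0$, then $|Q(t,2w)|\le4R$, and
\begin{align*}
F(2w)\ge-h(t,2w)Q(t,2w)&\ge-h(t,w)Q(t,2w)-CR^{1+\beta}\\
&\ge-2u(t,w)-CR^2-CR^{1+\beta}.
\end{align*}
Taking the supremum over $t\in I_w$ we obtain \eqref{homogeneous}. It gives
$J(2R)\ge J(R)-CR^\beta$, and (2) follows from \eqref{decrease}.
\end{proof}

\subsection{Example}
$\eta(t)=t^m$, where $m\ge4$ is even.

Then $W_\eta$ is the domain $\Omega_m$ of theorem \ref{sharp}, and its
boundary is real analytic. In the local coordinates $\zeta$ and
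$w'=we^{-i\zeta}$ the function \eqref{localdef} becomes
$$
-2\re w'+e^{-y}|w'|^2+e^yt^m .
$$
Since $t^m$ is not harmonic, the points of $\Gamma$ have type $m$. By lemma
\ref{worm} all other boundary points have type $2$.

Here $\tau(R)=R^{1/(m-1)}$. If $u$ is as in theorem \ref{sharp}, then
proposition \ref{obstruction} gives $R^{1/(m-1)}\le CR^\beta$ for small $R$.
Hence $\beta\le1/(m-1)$, and theorem \ref{sharp} is proved. \qed

\medskip
This obstruction is global, since \eqref{localdef} is a real analytic
plurisubharmonic local defining function near every boundary point.

\subsection{Example}
$\eta(t)=\exp(-|t|^{-\mu})$ for $t$ near $0$, where $\mu>0$.

The points of $\Gamma$ are now of infinite type. In this family the Dini
condition of theorem \ref{general} gives the exact threshold.

\begin{prop}
If $\mu<1$, then $W_\eta$ has property $(D^1)$, but it does not have property
$(D^{1,\alpha})$ for any $\alpha>0$. If $\mu\ge1$, then $W_\eta$ does not
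have property $(L)$.
\end{prop}

\begin{proof}
The function $\tau(R)$ is comparable to $(\log\frac1R)^{-1/\mu}$. So both
negative statements follow from proposition \ref{obstruction}.

Let $\omega(\delta)=(\log\frac1\delta)^{-1/\mu}$, which is a gauge for
$\mu<1$. By theorem \ref{general} it is enough to verify $(P_\omega)$. On
$S(s)$ we have $-Cs\le Q<0$. There, by \eqref{product} and
\eqref{wormhessian},
$$
H_Q(v)\ge q(v)+\tfrac14\eta(t)|v_\zeta|^2-C|\partial Q(v)||v|-Cs|v|^2 .
$$
Therefore $\lambda_1=e^{Q/s}$ satisfies
$$
H_{\lambda_1}(v)=e^{Q/s}\Bigl(\frac{H_Q(v)}s
+\frac{|\partial Q(v)|^2}{s^2}\Bigr)
\ge\frac cs\bigl(q(v)+\eta(t)|v_\zeta|^2\bigr)-C|v|^2 .
$$
Let $\ell=(\frac12\log\frac1s)^{-1/\mu}$, so that $\eta(\ell)=\sqrt s$. Fix
$\chi\in C_c^\infty(\R)$ with $0\le\chi\le2$ and $\chi(x)=x^2$ for $|x|\le1$,
and let $\lambda_2=\chi(t/\ell)$. Then
$H_{\lambda_2}(v)=\frac12\ell^{-2}|v_\zeta|^2$ for $|t|\le\ell$. For
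$|t|\ge\ell$ we have $H_{\lambda_2}(v)\ge-C\ell^{-2}|v_\zeta|^2$, while
$\eta(t)/s\ge s^{-1/2}$, which is much larger than $\ell^{-2}$. Note that
$q(v)+|v_\zeta|^2$ is comparable to $|v|^2$. So, for small $s$, the function
$\lambda=\frac13(\lambda_1+\lambda_2)$ satisfies $0\le\lambda\le1$ and
$H_\lambda(v)\ge c\ell^{-2}|v|^2$ on $S(s)$. For $s=\delta\omega(\delta)$ the
number $\ell$ is comparable to $\omega(\delta)$, and $(P_\omega)$ follows.
\end{proof}

The weights $\lambda$ exist for every $\mu$ and are smooth across the
boundary. Hence $\partial W_\eta$ is always $B$-regular, and by \cite{Si}
every exponent $\gamma<1$ is admissible. Thus for $\mu\ge1$ we obtain smooth
$B$-regular domains for which the limiting exponent $\gamma=1$ is not
attained, even in the weak sense of property $(L)$. In particular finite type
cannot be replaced by $B$-regularity in theorem \ref{main}.

\end{document}
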